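\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prp}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{q}[thm]{Question}
\newtheorem{rem}[thm]{Remark}

\newcommand{\F}{\mathcal{F}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\EL}{\mathrm{EL}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\diag}{\mathrm{diag}}

\begin{document}

\title{Higher fixed-point spectra for isometric group actions on $L_{p}$-spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For a locally compact second countable group $G$, let $\F_k(G)$ be the set of $1<p<\infty$ such that the cohomology of $G$ vanishes in degrees $1,\dots,k$ for all isometric representations on $L_p$-spaces. Dru\c{t}u conjectured, and Marrakchi and de la Salle proved, that $\F_1(G)$ is an interval. We prove that in every degree the conjecture holds for $p\leq2$, and that it holds for $p>2$ up to the loss of one degree. In particular $\F_\infty(G)$ is an interval.

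The loss cannot be avoided. We determine all the sets $\F_2(G)$ for finitely generated groups: a non-empty set occurs if and only if it is coanalytic and meets $(1,2]$ in an interval containing $2$. For instance, there is a group with the higher Kazhdan property $[T_2]$ which has non-zero second cohomology in an $L_p$-space for every $p\neq2$.
\end{abstract}

\section{Introduction}

How the rigidity of a group depends on the exponent $p$ has been a guiding question in the study of isometric actions on $L_p$-spaces since the work of Bader, Furman, Gelander and Monod \cite{BFGM}. A group has property $(F_{L_p})$ if all its affine isometric actions on $L_p$-spaces have a fixed point, that is, if its first cohomology vanishes in all isometric representations on such spaces. For $1\leq p\leq2$ this is Kazhdan's property $(T)$ (\cite{BFGM}, \cite{BGM}). Dru\c{t}u conjectured that the set of $p$ for which $(F_{L_p})$ holds, called the fixed-point spectrum, is always an interval (see Question 1.8 in \cite{CDH}). The analogous problem for $\ell_p$ was solved by Czuro\'n \cite{Cz} and by Lavy and Olivier \cite{LO}. The conjecture itself was proved by Marrakchi and de la Salle \cite{MS}.

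Much of the subject has since moved to higher degrees. Bader and Sauer (\cite{BS1}, \cite{BS2}) say that a group has property $[T_k]$ if its cohomology vanishes in degrees $1,\dots,k$ for all unitary representations, and property $(T_k)$ if this holds for those without non-zero invariant vectors. Bader, Bader, Bader and Sauer \cite{BBBS} proved that lattices in simple Lie groups of rank $r\geq2$ satisfy the $L_p$-version of $(T_{r-1})$ for all $1\leq p<\infty$. They conjectured that, for every group, $(T_k)$ implies its $L_1$-version, as it does for $k=1$.

This paper studies the dependence on $p$ in higher degrees, for arbitrary groups. By an \emph{$L_p$-representation} we mean a strongly continuous representation by linear isometries on a separable complex $L_p$-space.

\begin{df}
Let $G$ be a locally compact second countable group and $k\geq1$. The \emph{fixed-point spectrum of $G$ in degree $k$} is the set $\F_k(G)$ of all $p\in(1,\infty)$ such that
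$$H^i(G,E)=0\quad\text{for all }1\leq i\leq k\text{ and all $L_p$-representations }E\text{ of }G.$$
We put $\F_\infty(G)=\bigcap_k\F_k(G)$.
\end{df}

Thus $\F_1(G)$ is the usual spectrum with the endpoint $1$ left out. The proofs in \cite{LO} and \cite{MS} apply non-linear maps to the values of a primitive of a cocycle, an operation which is specific to degree one. Our first result shows that most of Dru\c{t}u's conjecture nevertheless holds in all degrees.

\begin{thm}\label{thm-conn}
Let $G$ be a locally compact second countable group and $k\geq1$.\\
(i) If $\F_k(G)$ is non-empty, it contains $2$.\\
(ii) If $q\in\F_k(G)$ and $q<2$, then $[q,2]\subset\F_k(G)$.\\
(iii) If $q\in\F_{k+1}(G)$ and $q>2$, then $[2,q]\subset\F_k(G)$.\\
Hence $\F_k(G)$ contains the convex hull of $\F_{k+1}(G)$, and $\F_\infty(G)$ is empty or an interval.
\end{thm}

For $k=1$, the loss of a degree in (iii) is unnecessary by \cite{MS}. For $k=2$ the situation is as different as it could be. Our second result is a complete description of the spectra in degree two. Recall that a set of reals is coanalytic if its complement is empty or a continuous image of the Baire space $\N^{\N}$. Every Borel set is coanalytic.

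\begin{thm}\label{thm-class}
For a non-empty set $F\subset(1,\infty)$, the following are equivalent:\\
(i) $F=\F_2(G)$ for some countable group $G$;\\
(ii) $F=\F_2(G)$ for some finitely generated group $G$ with $\F_1(G)=(1,\infty)$;\\
(iii) $F$ is coanalytic, and $F\cap(1,2]$ is an interval containing $2$.
\end{thm}

So $\F_2(G)$ can be $(1,\infty)\setminus\{3\}$, or the set of integers $\geq2$, or $[3/2,\infty)$, or a non-Borel set. The extreme case $F=\{2\}$ can be made more precise.

\begin{cor}\label{cor-T2}
There is a finitely generated group $G$, with property $[T_2]$ and with property $(F_{L_p})$ for all $1<p<\infty$, such that for every $p\in[1,\infty)\setminus\{2\}$ some $L_p$-representation $E$ without non-zero invariant vectors satisfies $H^2(G,E)\neq0$.
\end{cor}

In particular the conjecture of \cite{BBBS} fails for $k=2$, and it cannot be repaired by replacing $L_1$ with any $L_p$, $p\neq2$.

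\medskip

The proof of Theorem \ref{thm-conn} is linear. As in \cite{MS}, we pass to the Maharam extension. There we exhibit any $L_p$-representation, $q<p<2$, as a summand of the kernel of a surjective intertwiner of $L_q+L_2$. This is an equivariant form of the real interpolation method. The space $L_q+L_2$ is in turn a summand of the $L_q$-space of a Poisson process, a fact which goes back to \cite{Ro} and \cite{JMST}.

For Theorem \ref{thm-class}, we show that the existence of a non-zero equivariant map from any given countable module to an $L_p$-representation can be encoded in the second cohomology of a finitely generated group. We then build modules which admit such maps only for prescribed values of $p$. The encoding uses Steinberg groups over the infinite sum rings of algebraic K-theory \cite{Wa}.

Section 2 collects general facts on $L_p$-representations and their cohomology. Section 3 proves Theorem \ref{thm-conn}. Section 4 proves a vanishing result for Steinberg groups. Theorem \ref{thm-class} and Corollary \ref{cor-T2} are proved in Section 5.

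\section{Isometric representations on $L_p$-spaces}

In this section $1<p<\infty$.

\subsection{Representations attached to non-singular actions}

A Banach $G$-module $E$ is a \emph{summand} of another one $E'$ if the identity of $E$ factors through $E'$ by bounded equivariant linear maps. Then $H^i(G,E')=0$ implies $H^i(G,E)=0$.

Let $G$ act non-singularly on a standard $\sigma$-finite measure space $(X,\mu)$, and define $J_g$ by $\mu(gB)=\int_BJ_g\,d\mu$. The \emph{canonical representation} on $L_p(X)$ is
$$(g^{-1}f)(x)=J_g(x)^{1/p}f(gx).$$
For $p\neq2$, the Banach--Lamperti theorem says that every $L_p$-representation is a canonical one twisted by a cocycle with values in the circle $\mathbb{T}$. It is therefore a summand of a canonical representation: it consists of the functions $zf(x)$ on the skew product $X\times\mathbb{T}$ (see Section 2 and the proof of Proposition 3.1 in \cite{MS}).

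\subsection{Invariant vectors}

Let $H$ be a group of linear isometries of an $L_p$-space $E$. By the Alaoglu--Birkhoff theorem \cite{AB}, there is a contractive projection $P_H$ onto the space $E^H$ of invariant vectors whose kernel is the closed span of the vectors $hx-x$. The vector $P_Hx$ lies in the closed convex hull of $Hx$. We will use the following properties.

\begin{itemize}
\item[(P1)] $P_{gHg^{-1}}=gP_Hg^{-1}$. If $H\subset H'$ then $P_{H'}P_H=P_{H'}$. If $H$ and $H'$ commute then $P_HP_{H'}=P_{HH'}$.
\item[(P2)] If $H$ is the increasing union of groups $H_j$, then $P_{H_j}\to P_H$ strongly.
\item[(P3)] If $\|P_Hx\|=\|x\|$, then $x\in E^H$.
\item[(P4)] $E^H$ is isometric to an $L_p$-space.
\item[(P5)] If $H$ is countable and has property $(T)$, there is a finitely supported probability measure $m$ on $H$ such that $1-m$ is invertible on $\ker P_H$.
\end{itemize}
Properties (P1) and (P2) follow from the description of $P_H$, and (P3) from strict convexity. Property (P4) holds for the range of any contractive projection \cite{BL}. Property (P5) follows from Theorem A in \cite{BFGM} and uniform convexity.

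\subsection{Cohomology}

Cohomology is computed with continuous cochains. A surjection of Banach spaces has a continuous section by the Bartle--Graves theorem, so a short exact sequence of Banach $G$-modules gives a long exact sequence. The next lemma is a version of the ultrapower argument of \cite{BS1} which needs no finite presentation.

\begin{lem}\label{lem-closed}
Let $\Lambda$ be a finitely generated group, $E$ an $L_p$-representation of $\Lambda$, and $c$ an $i$-cocycle which is a pointwise limit of coboundaries $d\beta_j$. Then $c$ is a coboundary in each of the following cases:\\
(i) $i=1$ and $\Lambda$ has property $(T)$;\\
(ii) $i=2$ and $p\in\F_1(\Lambda)$.
\end{lem}

\begin{proof}
(i) We may take $\beta_j\in\ker P_\Lambda$. Then $(\beta_j)$ converges by (P5).

(ii) Let $S$ be a finite symmetric generating set, and put
$$r_j=\inf_{v\in E}\max_{s\in S}\|\beta_j(s)-(sv-v)\|.$$
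After subtracting a $1$-coboundary from $\beta_j$, we have $\|\beta_j(s)\|\leq r_j+1$ on $S$. Since $\beta_j(gh)=\beta_j(g)+g\beta_j(h)-d\beta_j(g,h)$, it follows that $\|\beta_j(g)\|\leq C_g(r_j+1)$ for all $g$, with $C_g$ independent of $j$. If $(r_j)$ has a bounded subsequence, a pointwise weak limit of a subsequence of $(\beta_j)$ is a primitive of $c$.

Otherwise $r_j\to\infty$, and $(\beta_j/r_j)_j$ defines a $1$-cocycle with values in an ultrapower of $E$. The ultrapower is an $L_p$-space, and the values of the cocycle lie in a separable invariant closed sublattice. So the cocycle is a coboundary, which contradicts the definition of $r_j$.
\end{proof}

\begin{lem}\label{lem-coan}
If $G$ is finitely generated, then $\F_2(G)$ is coanalytic.
\end{lem}

\begin{proof}
We may ignore $p=2$. By Section 2.1, and after taking a product with a trivial action, it is enough to consider canonical representations of non-singular actions on $[0,1]$. These actions form a Polish space. So do the maps $c:G^i\to L_0[0,1]$, for $i=1,2$. The triples consisting of an exponent $p$, an action, and an $L_p$-valued $i$-cocycle $c$ form a Borel set.

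Let $S$ be a finite symmetric generating set, and let $\mathcal D$ be a countable set of step functions which is dense in every $L_p[0,1]$. By the weak compactness argument of the previous proof, $c$ is a coboundary if and only if there is an integer $N$ with the following property. For every finite set $D\subset G^i$ and every rational $\varepsilon>0$, there is a finitely supported $(i-1)$-cochain $\beta$ with values in $\mathcal D\cup\{0\}$ such that $\|\beta\|_p\leq N$ on $S^{i-1}$ and $\|d\beta-c\|_p<\varepsilon$ on $D$. This is a Borel condition. So the complement of $\F_2(G)$ is a projection of a Borel set, hence analytic.
\end{proof}

\section{About the connectedness of the higher spectra}

Here $G$ is locally compact and second countable. For a measure space $(Y,\nu)$ and $1<q<\infty$, put
$$Z_q(Y)=\begin{cases}L_q(Y)+L_2(Y)&\text{if }q\leq2,\\ L_q(Y)\cap L_2(Y)&\text{if }q\geq2.\end{cases}$$
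The dual of $Z_q(Y)$ is $Z_{q'}(Y)$, where $q'$ is the conjugate exponent. The following lemma records that two classical complemented embeddings are equivariant; for the second one, compare Section 8 of \cite{JMST}.

\begin{lem}\label{lem-poisson}
Let $1<q<\infty$. The following modules are summands of $L_q$-representations:\\
(i) every unitary representation of $G$ on a separable Hilbert space;\\
(ii) $Z_q(Y)$, for every measure-preserving action of $G$ on a standard $\sigma$-finite space $(Y,\nu)$.
\end{lem}

\begin{proof}
(ii) Let $(\Omega,\mathbb P)$ be the Poisson point process on $Y$ with intensity $\nu$. The group $G$ acts on $\Omega$ and preserves $\mathbb P$. For $f\in L_1(Y)\cap L_\infty(Y)$, put
$$(If)(\omega)=\sum_{y\in\omega}f(y)-\int f\,d\nu .$$
The map $I$ is equivariant, $\mathbb E[If\cdot Ih]=\int fh\,d\nu$, and $\|If\|_1\leq2\|f\|_1$. For $q\leq2$ we get $\|If\|_q\leq\|f\|_2$, and $\|If\|_q\leq2\|f\|_q$ by interpolation. For $q\geq2$, Rosenthal's inequality \cite{Ro} gives $\|If\|_q\leq C_q(\|f\|_2+\|f\|_q)$. So $I$ extends to a bounded map $I_q:Z_q(Y)\to L_q(\Omega)$ for every $q$. The transpose of $I_{q'}$ is an equivariant map $L_q(\Omega)\to Z_q(Y)$, and it is a left inverse of $I_q$ by the covariance formula.

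(i) Argue in the same way with the Gaussian action of the underlying orthogonal representation. All $L_q$-norms are equivalent on the first chaos, and the complexified first chaos has the given representation as a summand.
\end{proof}

The next proposition is the main step. It links an exponent $p$ to any exponent further away from $2$.

\begin{prp}\label{prp-exact}
Let $1<q<\infty$, let $p$ lie strictly between $q$ and $2$, and let $E$ be an $L_p$-representation of $G$. There are a measure-preserving action of $G$ on a space $Y$, a Banach $G$-module $W$ having $E$ as a summand, and an exact sequence of $G$-modules
$$\begin{array}{ll}
0\to W\to Z_q(Y)\to Z_q(Y)\to0&\text{if }q<p<2,\\[2pt]
0\to Z_q(Y)\to Z_q(Y)\to W\to0&\text{if }2<p<q.
\end{array}$$
\end{prp}

\begin{proof}
We may assume that $E=L_p(X,\mu)$ is canonical. The dual of the canonical representation on $L_{p'}(X)$ is the one on $L_p(X)$. So the second case follows from the first one, for $q'<p'<2$, by taking duals. Assume that $q<p<2$.

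Let $Y=X\times\R$ be the Maharam extension, with the measure $d\nu=e^t\,d\mu\,dt$ and the $\nu$-preserving action $g(x,t)=(gx,t-\log J_g(x))$. The operator
$$(T\xi)(x,t)=e^{1/p}\,\xi(x,t+1)$$
commutes with $G$. On $L_s(Y)$ it is $e^{1/p-1/s}$ times an invertible isometry, so $1-T$ is invertible on $L_s(Y)$ for $s\neq p$. Taking $s=q$ and $s=2$, we see that $1-T$ maps $Z_q(Y)$ onto itself. Let $W$ be its kernel in $Z_q(Y)$.

A measurable function $\xi$ belongs to $Z_q(Y)$ if and only if $\int\Phi(|\xi|)\,d\nu<\infty$, where $\Phi(a)=\min(a^q,a^2)$. For $a>0$ we have
$$\sum_{j\in\Z}e^j\,\Phi(e^{-j/p}a)=a^q\sum_{j\leq p\log a}e^{j(1-q/p)}+a^2\sum_{j>p\log a}e^{j(1-2/p)}\asymp a^p ,$$
with constants depending only on $p$ and $q$. Hence, if $T\xi=\xi$,
$$\int_Y\Phi(|\xi|)\,d\nu\asymp\int_{X\times[0,1)}|\xi|^p\,d\nu .$$
So $W$ consists of the functions $\xi$ such that $e^{t/p}\xi(x,t)$ is $1$-periodic in $t$ and $\xi\in L_p(X\times[0,1))$. By the closed graph theorem, the norm of $W$ is equivalent to the norm of $L_p(X\times[0,1))$. Therefore the maps
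$$E\to W,\quad f\mapsto e^{-t/p}f(x),\qquad\qquad W\to E,\quad \xi\mapsto\int_0^1e^{t/p}\xi(\cdot,t)\,dt$$
are bounded. They are equivariant, the second one by periodicity, and their composition is the identity of $E$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-conn}]
Assertion (i) follows from Lemma \ref{lem-poisson}(i). Let $p$ lie strictly between $q$ and $2$, let $E$ be an $L_p$-representation, and take $W$ and $Z=Z_q(Y)$ from Proposition \ref{prp-exact}.

(ii) By Lemma \ref{lem-poisson}(ii), $H^i(G,Z)=0$ for $1\leq i\leq k$. The exact sequence
$$H^{i-1}(G,Z)\to H^i(G,W)\to H^i(G,Z)$$
gives $H^i(G,E)=0$ for $2\leq i\leq k$. By (i), $G$ has property $(T)$. So $H^1(G,E)=0$ by Theorem 1.3 in \cite{BFGM}.

(iii) Now $H^i(G,Z)=0$ for $1\leq i\leq k+1$. The exact sequence
$$H^{i}(G,Z)\to H^i(G,W)\to H^{i+1}(G,Z)$$
gives $H^i(G,E)=0$ for $1\leq i\leq k$.
\end{proof}

\begin{rem}
The argument does not reach $q=1$, because the projections in Lemma \ref{lem-poisson} are unbounded on $L_1$.
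\end{rem}

\section{Steinberg groups over infinite sum rings}

Following Wagoner \cite{Wa}, an \emph{infinite sum ring} is a unital ring $R$ with elements $s_1,s_2,t_1,t_2$ and a unital endomorphism $\phi$ such that
$$t_is_j=\delta_{ij},\qquad s_1t_1+s_2t_2=1,\qquad \phi=\sigma_1+\sigma_2\circ\phi,$$
where $\sigma_i(r)=s_irt_i$. One should think of $\phi(r)$ as $r\oplus r\oplus\cdots$. The aim of this section is the following result.

\begin{prp}\label{prp-St}
Let $R$ be an infinite sum ring which is finitely generated as a ring. Then $\F_1(\St_n(R))=(1,\infty)$ for $n\geq9$, and $\F_2(\St_n(R))=(1,\infty)$ for $n\geq12$.
\end{prp}

In degree one, Mimura \cite{Mim} proved the corresponding statement for elementary groups over arbitrary finitely generated rings. Our proof treats both degrees together. An Eilenberg swindle kills a class on smaller Steinberg groups; it uses commuting subgroups and spectral gap in the manner of \cite{BRS} and \cite{BS1}. We then glue by means of a complex of fixed vectors, as in \cite{DJ}. The special feature of our rings is that the projections onto these fixed vectors commute exactly.

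\subsection{Algebraic preliminaries}

For a finite set $I$ with $|I|\geq3$, the Steinberg group $\St_I$ has generators $x_{ij}(r)$, for $i\neq j$ in $I$ and $r\in R$. They are additive in $r$ and satisfy
$$[x_{ij}(r),x_{jl}(r')]=x_{il}(rr')\quad(i\neq l),\qquad [x_{ij}(r),x_{hl}(r')]=1\quad(j\neq h,\ i\neq l).$$
Every element has a matrix in the elementary group $\EL_I(R)$. Write $[n]=\{1,\dots,n\}$ and $\Gamma=\St_n(R)=\St_{[n]}$. Let $\Gamma_I$ be the image of $\St_I$ in $\Gamma$. We use three known facts.

\begin{itemize}
\item[(S1)] $\St_I$ has property $(T)$ (\cite{EJ}, Section 6).
\item[(S2)] $H_1(\St_I,\Z)=H_2(\St_I,\Z)=0$ if $|I|\geq5$ (\cite{Mil}, proof of Theorem 5.10).
\item[(S3)] For $j\notin I$, the elements $x_{ij}(r)$ with $i\in I$ generate a copy of the column module $R^I$, on which $\St_I$ acts by conjugation through its matrices. The same holds for rows. Consequently, if $I\neq[n]$, an element of $\St_I$ with trivial matrix has central image in $\Gamma$ (\cite{Mil}, proof of Theorem 5.1).
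\end{itemize}

The matrix
$$u=\begin{pmatrix}s_1&s_2t_1\\0&t_2\end{pmatrix}\qquad\text{has inverse}\qquad u^{-1}=\begin{pmatrix}t_1&0\\s_1t_2&s_2\end{pmatrix}.$$
The column $y=\binom{t_1}{t_2}$ is also invertible, with inverse $(s_1\ s_2)$. For an invertible column $v$ of length two, the $3\times3$ matrix
$$w(v)=\begin{pmatrix}1&v\\0&1\end{pmatrix}\begin{pmatrix}1&0\\-v^{-1}&1\end{pmatrix}\begin{pmatrix}1&v\\0&1\end{pmatrix}=\begin{pmatrix}0&v\\-v^{-1}&0\end{pmatrix}$$
lies in $\EL_3(R)$. Hence so does $w(uy)w(-y)=\diag(u,\,y^{-1}u^{-1}y)$.

Given distinct indices $h,a,b$, a \emph{compression} for $(h,a,b)$ is an element $g\in\Gamma_{\{h,a,b\}}$ having this matrix in the coordinates $(h,a,b)$. By (S3), for $j\notin\{h,a,b\}$ it satisfies
\begin{equation}\label{eq-comp}
\begin{aligned}
g\,x_{hj}(r)\,g^{-1}&=x_{hj}(s_1r),&\qquad g\,x_{aj}(s_1r)\,g^{-1}&=x_{hj}(s_2r),\\
g\,x_{jh}(r)\,g^{-1}&=x_{jh}(rt_1),& g\,x_{ja}(rt_1)\,g^{-1}&=x_{jh}(rt_2),
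\end{aligned}
\end{equation}
and it normalizes $x_{bj}(R)$ and $x_{jb}(R)$. Exchanging the subscripts $1$ and $2$ gives a second kind of compression.

Let $m=n-2\geq3$, $\Lambda=\St_m(R)$, and let $\iota:\Lambda\to\Gamma$ be the natural map. A ring endomorphism $\alpha$ of $R$, not necessarily unital, induces a homomorphism
$$\hat\alpha:\Lambda\to\Gamma,\qquad x_{ij}(r)\mapsto x_{ij}(\alpha(r)).$$
We call $\alpha$ and $\beta$ \emph{orthogonal} if $\alpha(R)\beta(R)=\beta(R)\alpha(R)=0$.

\begin{lem}\label{lem-endo}
(i) If $\alpha$ and $\beta$ are orthogonal, then $\hat\alpha$ and $\hat\beta$ have commuting images, and $\widehat{\alpha+\beta}$ is their pointwise product.\\
(ii) For $i=1,2$ there is $\gamma\in\Gamma$ such that $\widehat{\sigma_i\circ\alpha}=\Ad(\gamma)\circ\hat\alpha$ for every $\alpha$.
\end{lem}

\begin{proof}
(i) The relations show that $x_{ij}(\alpha(r))$ commutes with $x_{hl}(\beta(r'))$ when $(h,l)\neq(j,i)$. The remaining case follows by writing $x_{ij}(\alpha(r))=[x_{il}(\alpha(r)),x_{lj}(\alpha(1))]$ for a third index $l$. The product formula can then be checked on generators.

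(ii) Let $\gamma$ be a product, over $h\in[m]$, of compressions of the appropriate kind for $(h,m+1,m+2)$. By (\ref{eq-comp}), it conjugates $x_{hl}(r)$ to $x_{hl}(s_irt_i)$ for all $h\neq l$ in $[m]$.
\end{proof}

The following lemma will be used in Section 5.

\begin{lem}\label{lem-units}
Let $n\geq7$. There is an injective homomorphism $z:R^\times\to\Gamma$ which is equivariant for all ring automorphisms of $R$ and sends central units to central elements.
\end{lem}

\begin{proof}
Let $\kappa\in\Lambda$ have trivial matrix. For every $\alpha$, the element $\hat\alpha(\kappa)$ has trivial matrix too, so it is central by (S3). Lemma \ref{lem-endo} gives
$$\hat\phi(\kappa)=\hat\sigma_1(\kappa)\,\widehat{\sigma_2\circ\phi}(\kappa)=\iota(\kappa)\,\hat\phi(\kappa),$$
so $\iota(\kappa)=1$. Thus an element of $\Gamma_I$ is determined by its matrix whenever $|I|\leq n-2$.

Diagonal matrices normalize $\EL_3(R)$. For a unit $v$, let $\langle v\rangle$ be the class of $\diag(v,1,1)$ modulo $\EL_3(R)$. Conjugation by the matrix of a compression shows that $\langle1+\sigma_i(v-1)\rangle=\langle v\rangle$. Since
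$$\phi(v)=\big(1+\sigma_1(v-1)\big)\big(1+\sigma_2(\phi(v)-1)\big),$$
we get $\langle\phi(v)\rangle=\langle v\rangle\langle\phi(v)\rangle$. Hence $\diag(v,1,1)\in\EL_3(R)$.

For $h\in[n]$, choose a three-element set $I$ containing $h$. Let $d_h(v)\in\Gamma_I$ be the element whose matrix is diagonal, with entry $v$ at $h$ and $1$ elsewhere. It does not depend on $I$, since two choices lie in a common five-element set. Any identity between $d_h(v)$ and a second element $d_l(v')$ or $x_{ij}(r)$ takes place in some $\Gamma_I$ with $|I|=3$, so it can be checked on matrices. Therefore $z(v)=d_1(v)\cdots d_n(v)$ has the required properties.
\end{proof}

\subsection{Proof of Proposition \ref{prp-St}}

Let $E$ be an $L_p$-representation of $\Gamma$, with $1<p<\infty$. We start with the swindle.

\begin{lem}\label{lem-local}
Let $n\geq7$, $i\in\{1,2\}$, and let $c$ be an $i$-cocycle of $\Gamma$ with values in $E$. Then $\iota^*c$ is a pointwise limit of coboundaries of $\Lambda$.
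\end{lem}

\begin{proof}
For $j\geq1$, put $\alpha_j=\sigma_2^{j-1}\circ\sigma_1$ and $\phi_j=\sigma_2^j\circ\phi$. Then
$$\phi=\alpha_1+\cdots+\alpha_j+\phi_j$$
is a sum of pairwise orthogonal endomorphisms. Fix $j$ and let $B=\Lambda^j$. By Lemma \ref{lem-endo}(i), there is a homomorphism $\rho:\Lambda\times B\to\Gamma$ given by $\hat\alpha_j$ on $\Lambda$ and by $\hat\alpha_1,\dots,\hat\alpha_{j-1},\hat\phi_j$ on the factors of $B$. Its restriction to the diagonal is $\hat\phi$. Put $P=P_{\rho(\Lambda)}$ and $P'=P_{\rho(B)}$. As a $(\Lambda\times B)$-module,
$$E=(1-P')E\ \oplus\ PP'E\ \oplus\ (1-P)P'E .$$
We examine the three components of the class of $\hat\alpha_j^*c$.

This class is restricted from $\Lambda\times B$. Since inner automorphisms act trivially on cohomology, it is fixed by the action of $B$ on the coefficients. By (S1) and (P5), its first component is killed by an automorphism of the $\Lambda$-module $(1-P')E$, so it is zero. The second component is zero by (S2), because $\Lambda$ acts trivially on $PP'E$.

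On the third summand $B$ acts trivially. By (S2) and the Hochschild--Serre spectral sequence, every class of degree $i$ of $\Lambda\times B$ with these coefficients is inflated from $\Lambda$. So its restrictions to the first factor and to the diagonal coincide. We conclude that $\hat\alpha_j^*c$ is cohomologous to
$$c_j=(1-P)P'\,\hat\phi^*c .$$

Let $H_j$ be the group generated by $\hat\alpha_1(\Lambda),\dots,\hat\alpha_j(\Lambda)$. By (P1),
$$(1-P)P'=P_{\hat\phi_j(\Lambda)}(P_{H_{j-1}}-P_{H_j}),$$
and by (P2) this tends strongly to $0$ as $j\to\infty$. The cochain $\hat\phi^*c$ does not depend on $j$, so $c_j\to0$ pointwise. Finally, $\hat\alpha_j=\Ad(\gamma_j)\circ\iota$ for some $\gamma_j\in\Gamma$, by Lemma \ref{lem-endo}(ii). Hence $\iota^*c$ is cohomologous to $\gamma_j^{-1}c_j$, which also tends to $0$.
\end{proof}

We write $P_I$ for $P_{\Gamma_I}$.

\begin{lem}\label{lem-square}
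If $I,J\subset[n]$ intersect and have at least three elements each, then $P_JP_I=P_{I\cup J}$.
\end{lem}

\begin{proof}
Let $v$ be fixed by $\Gamma_I$. By (P1), it suffices to show that $P_Jv$ is fixed by $\Gamma_{I\cup J}$. This is clear if $J\subset I$. Otherwise choose $j\in J\setminus I$ and $h\in I\cap J$.

Let $a\in I\setminus J$, choose $b\in I\setminus\{h,a\}$, and let $g\in\Gamma_I$ be a compression for $(h,a,b)$. The group $\Gamma_J$ is generated by the groups $x_{lj}(R)$ and $x_{jl}(R)$ with $l\in J\setminus\{j\}$, and $g$ conjugates each of them into itself. So $H=g^{-1}\Gamma_Jg$ contains $\Gamma_J$. By (P1),
$$P_H(P_Jv)=P_Hv=g^{-1}P_Jgv=g^{-1}P_Jv .$$
This vector has the same norm as $P_Jv$, so $P_Jv$ is fixed by $H$, by (P3). By (\ref{eq-comp}), $H$ contains $x_{aj}(s_1R)$ and $x_{ja}(Rt_1)$. The second kind of compression shows likewise that $P_Jv$ is fixed by $x_{aj}(s_2R)$ and $x_{ja}(Rt_2)$. As $R=s_1R+s_2R=Rt_1+Rt_2$, it is fixed by $x_{aj}(R)$ and $x_{ja}(R)$. These groups, for $a\in I\setminus J$, generate $\Gamma_{I\cup J}$ together with $\Gamma_J$.
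\end{proof}

\begin{lem}\label{lem-glue}
Let $n\geq8$ and $i\in\{1,2\}$. If $i=2$, assume that $p\in\F_1(\St_{n-2}(R))$. Then a class in $H^i(\Gamma,E)$ is zero as soon as its pull-back to $\St_I$ is zero for every $I\subset[n]$ with $|I|=n-1$.
\end{lem}

\begin{proof}
Let $\Sigma=[5]$. For $\tau\subset\Sigma$, put $\Pi_\tau=P_{[n]\setminus\tau}$ and let $E^\tau$ be its range. We claim that the alternating cochain complex
$$C^r=\bigoplus_{|\tau|=r+1}E^\tau\qquad(r\geq0),$$
with the simplicial differential $\delta$, is exact in degrees $1$ and $2$.

By Lemma \ref{lem-square}, $\Pi_\tau\Pi_{\tau'}=\Pi_{\tau\cap\tau'}$. For $\eta\subset\Sigma$, let $E_\eta$ be the subspace of $E^\Sigma$ on which $\Pi_{\Sigma\setminus\{a\}}$ equals $0$ for $a\in\eta$ and $1$ for $a\notin\eta$. Then $E^\tau=\bigoplus_{\eta\subset\tau}E_\eta$. So the complex is the direct sum, over $\eta$, of the complexes of $E_\eta$-valued cochains supported on the faces containing $\eta$. For $\eta=\emptyset$ this is the cochain complex of a simplex. For $\emptyset\neq\eta\neq\Sigma$ it is a shift of the augmented cochain complex of the simplex $\Sigma\setminus\eta$, which is exact. For $\eta=\Sigma$ it is concentrated in degree $4$. This proves the claim.

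Let $i=1$. For each $a\in\Sigma$, the cocycle equals $dv_a$ on $\Gamma_{[n]\setminus\{a\}}$, for some $v_a\in E$. The family $(v_b-v_a)$ is a cocycle in $C^1$, so it equals $(w_b-w_a)$ with $w_a\in E^{\{a\}}$. The vector $v=v_a-w_a$ does not depend on $a$. The cocycle equals $dv$ on every $\Gamma_{[n]\setminus\{a\}}$, hence on $\Gamma$.

Let $i=2$, and let $\widetilde\Gamma$ be the extension of $\Gamma$ by $E$ defined by the class. For $a\in\Sigma$, the map $\St_{[n]\setminus\{a\}}\to\Gamma$ lifts to a homomorphism $\psi_a$ with values in $\widetilde\Gamma$. On $\St_{[n]\setminus\{a,b\}}$, the lifts $\psi_a$ and $\psi_b$ differ by a $1$-cocycle. By assumption it is a coboundary, so on this group
$$\psi_b=\Ad(v_{ab})\circ\psi_a,\qquad v_{ab}=-v_{ba}\in E.$$
Then $v_{ab}+v_{bl}+v_{la}\in E^{\{a,b,l\}}$, so $\delta v$ is a cocycle in $C^2$. By the claim, $\delta v=\delta w$ for some $w\in C^1$. Replacing $v$ by $v-w$ preserves the displayed equations, so we may assume that $\delta v=0$. Then $v_{ab}=v_b-v_a$ for some vectors $v_a\in E$, and the lifts $\Ad(-v_a)\circ\psi_a$ agree on common generators. This gives a lift of every generator of $\Gamma$. A Steinberg relation involves at most four indices, so it omits some $a\in\Sigma$, and the lifts satisfy it. Hence the extension splits.
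\end{proof}

\begin{proof}[Proof of Proposition \ref{prp-St}]
Let $i=1$ and $n\geq9$. By Lemmas \ref{lem-local} and \ref{lem-closed}(i), and the symmetry of the indices, every class in $H^1(\Gamma,E)$ vanishes on all $\St_I$ with $|I|=n-2$. Lemma \ref{lem-glue}, applied first to the groups $\St_I$ with $|I|=n-1$ and then to $\Gamma$, shows that it is zero.

Let $i=2$ and $n\geq12$. We have just seen that $\F_1(\St_l(R))=(1,\infty)$ for $l\geq n-3$. So the same argument applies, with Lemma \ref{lem-closed}(ii).
\end{proof}

\section{The fixed-point spectrum in degree two}

\subsection{From modules to groups}

Let $Q$ be a countable group and $A$ a countable $\Z[Q]$-module. We say that $p\in[1,\infty)$ is an \emph{exponent} of $A$ if $\Hom_Q(A,E_0)\neq0$ for some $L_p$-representation $E_0$ of $Q$.

\begin{prp}\label{prp-encode}
There is a finitely generated group $G$ with $\F_1(G)=(1,\infty)$ such that:\\
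(i) every $p\in(1,\infty)\setminus\F_2(G)$ is an exponent of $A$;\\
(ii) if $1\leq p<\infty$ and $E_0$ is an $L_p$-representation of $Q$ with $\Hom_Q(A,E_0)\neq0$, then $H^2(G,E)\neq0$ for some $L_p$-representation $E$ of $G$. Moreover $E^G=0$ if $E_0^Q=0$.
\end{prp}

We first need enough rings.

\begin{lem}\label{lem-ring}
There is a finitely generated infinite sum ring $R$ with an embedding $Q\to R^\times$, an action of $Q$ by ring automorphisms, and an equivariant embedding of $A$ into the group of central units of $R$.
\end{lem}

\begin{proof}
Let $\mathcal M$ be the ring of column-finite matrices, indexed by $\N=\{1,2,\dots\}$, over the commutative group ring $\Z[A]$. The group $Q$ acts on $\mathcal M$ entrywise and fixes the integer matrices. Let $s_1$ and $s_2$ be the matrices of the maps $l\mapsto2l-1$ and $l\mapsto2l$, and let $t_1,t_2$ be their transposes. For a sequence $(y_j)_{j\geq0}$ in $\mathcal M$, we have the block diagonal matrix
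$$\bigoplus_jy_j=\sum_js_2^js_1\,y_j\,t_1t_2^j .$$
With $\phi(r)=\bigoplus_jr$, the ring $\mathcal M$ is an infinite sum ring. There is a permutation matrix $w$ such that $\phi^2(r)=w\phi(r)w^{-1}$ for all $r$.

Let $\Delta$ be a diagonal matrix with entries in $A$, in which each element of $A$ occurs infinitely often. The matrix $\phi(\Delta)$ and all $Q$-translates of $\Delta$ are conjugates of $\Delta$ by permutation matrices. Each scalar matrix $a\cdot1$, $a\in A$, has the form $y'\Delta y''$ with integer matrices $y',y''$. Also, $Q$ embeds in the group of permutation matrices. List all the integer matrices just mentioned, with the inverses of the permutation matrices, as $y_0,y_1,\dots$, and put $y=\bigoplus_jy_j$.

The ring $R_0$ generated by $s_1,s_2,t_1,t_2,w^{\pm1},y$ contains every $y_j=t_1t_2^j\,y\,s_2^js_1$. Let $R$ be generated by $R_0$, $\phi(R_0)$ and $\Delta$. It is finitely generated, stable under $\phi$ and under $Q$, and contains the scalars $a\cdot1$.
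\end{proof}

\begin{proof}[Proof of Proposition \ref{prp-encode}]
By Lemmas \ref{lem-ring} and \ref{lem-units}, $Q$ embeds in a group $Q'=\St_{12}(R)$, where $R$ is a finitely generated infinite sum ring. Let $A'=\Z[Q']\otimes_{\Z[Q]}A$. Apply Lemma \ref{lem-ring} to $(Q',A')$, obtaining a ring $R'$, and put $N=\St_{12}(R')$. The group $Q'$ acts on $N$, and Lemma \ref{lem-units} embeds $A'$ equivariantly in the center of $N$. Define the finitely generated groups
$$\widehat G=N\rtimes Q',\qquad G=\widehat G/A' .$$

Let $E$ be an $L_p$-representation of $G$, with $1<p<\infty$. By Proposition \ref{prp-St}, $H^1(N,E)=H^2(N,E)=0$. Hence $H^i(\widehat G,E)=H^i(Q',E^N)$ for $i=1,2$. These groups vanish by (P4) and Proposition \ref{prp-St} again. The five-term exact sequence
\begin{equation}\label{eq-five}
0\to H^1(G,E)\to H^1(\widehat G,E)\to\Hom_{\widehat G}(A',E)\to H^2(G,E)\to H^2(\widehat G,E)
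\end{equation}
now gives $H^1(G,E)=0$ and
$$H^2(G,E)\cong\Hom_{\widehat G}(A',E)=\Hom_{Q'}(A',E^N)=\Hom_Q(A,E^N).$$
This proves that $\F_1(G)=(1,\infty)$, and it proves (i).

For (ii), let $E$ be the representation of $Q'$ induced from $E_0$, that is, an $\ell_p$-sum of copies of $E_0$ indexed by $Q'/Q$. We regard it as a representation of $G$ through $G\to Q'$. It has no non-zero invariant vector if $E_0$ has none, and $\Hom_{\widehat G}(A',E)=\Hom_Q(A,E)\neq0$. The group $N$ is perfect and acts trivially on $E$, so every $1$-cocycle of $\widehat G$ vanishes on $N$, and hence on $A'$. By (\ref{eq-five}), $\Hom_{\widehat G}(A',E)$ injects into $H^2(G,E)$.
\end{proof}

\subsection{Modules with prescribed exponents}

In $L_p(0,\infty)$, the sum of the indicator functions of $2^j$ disjoint unit intervals has norm $2^{j/p}$. We build this identity into a module, and let $p$ vary in an analytic set.

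\begin{prp}\label{prp-module}
Let $\mathcal S\subset[1,\infty)\setminus\{2\}$ be a non-empty analytic set. Assume that $1<q<p<2$ and $p\in\mathcal S$ imply $q\in\mathcal S$. There are a countable group $Q$ and a countable $\Z[Q]$-module $A$ such that:\\
(i) for each $p\in\mathcal S$ there is an $L_p$-representation $E_0$ with $E_0^Q=0$ and $\Hom_Q(A,E_0)\neq0$;\\
(ii) every exponent $q>1$ of $A$ lies in $\mathcal S$.
\end{prp}

\begin{proof}
Let $\mathcal N=\N^\N$, with coordinate functions $n_l:\mathcal N\to\{1,2,\dots\}$. Choose a continuous surjection $\pi:\mathcal N\to\mathcal S$ and put $\lambda=2^{1/\pi}$. Let $\mathcal A$ be a countable ring of continuous complex functions on $\mathcal N$ with the following properties. It contains $\mathbb Q(i)$, $\lambda$ and all $n_l^{\pm1}$. It is closed under complex conjugation, and under $h\mapsto\sqrt{1-h^2}$ for real $h$ with $|h|\leq1$.

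Let $Q$ be the group of linear transformations of the space of functions $\xi(x,t)$ on $\mathcal N\times(0,\infty)$ generated by:\\
- the multiplications by the functions of modulus one in $\mathcal A$;\\
- the finitely supported signed permutations of the intervals $(l-1,l]$, which are moved by translations;\\
- the dilation $(D\xi)(x,t)=\lambda(x)\,\xi(x,2t)$.\\
Let $e_l$ be the indicator function of $(l-1,l]$. Let $A$ be the $\Z[Q]$-module generated by the functions $f(x)e_1(t)$, $f\in\mathcal A$. It is a countable $\mathbb Q$-vector space.

\medskip

(i) Let $p=\pi(x)$. On the fiber over $x$, the group $Q$ acts by isometries of $L_p(0,\infty)$, without non-zero invariant vectors. The map $\xi\mapsto\xi(x,\cdot)$ is equivariant and non-zero.

\medskip

(ii) Let $\theta:A\to E_0$ be a non-zero equivariant homomorphism to an $L_q$-representation. It is $\mathbb Q$-linear, and $\theta(fe_1)\neq0$ for some $f\in\mathcal A$.

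\emph{Growth.} Put $y_l=\theta(fe_l)$. The norm of a real linear combination of the $y_l$ is unchanged by signed permutations of the coefficients. If $q\leq2$, then $L_q$ has type $q$ and cotype $2$, so
$$c\,r^{1/2}\leq\|y_1+\cdots+y_r\|\leq C\,r^{1/q}\qquad(r\geq1)$$
for some $c,C>0$. If $q>2$, the unconditional basic sequence $(y_l)$ has a subsequence equivalent to the unit vector basis of $\ell_2$ or of $\ell_q$, by the theorem of Kadec and Pe{\l}czy\'nski \cite{KP}. By symmetry, $\|y_1+\cdots+y_r\|$ is then comparable to $r^{1/2}$ or to $r^{1/q}$. Now $D^j$ maps $f(e_1+\cdots+e_{2^j})$ to $\lambda^jfe_1$. Therefore
\begin{equation}\label{eq-growth}
c\,2^{j/b}\leq\|\theta(\lambda^jfe_1)\|\leq C\,2^{j/a}\qquad(j\geq0),
\end{equation}
where $(a,b)=(q,2)$ if $q\leq2$, and $a=b\in\{2,q\}$ if $q>2$. We will find $x\in\mathcal N$ with $a\leq\pi(x)\leq b$. Since $2\notin\mathcal S$, this gives $q\in\mathcal S$ in all cases.

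\emph{A vector measure.} The uniform closure of the bounded real functions in $\mathcal A$ is the algebra $C(K)$ of real continuous functions on a metrizable compactification $K$ of $\mathcal N$. Let $h\in\mathcal A$ be real, and let $r>\|h\|_\infty$ be rational. Then $h=\frac r2(v+\bar v)$, where $v=h/r+i\sqrt{1-h^2/r^2}$ lies in $\mathcal A$ and has modulus one. It follows that
\begin{equation}\label{eq-mult}
\|\theta(hf'e_1)\|\leq\|h\|_\infty\,\|\theta(f'e_1)\|\qquad(f'\in\mathcal A).
\end{equation}
So $h\mapsto\theta(hf'e_1)$ extends to a bounded real-linear map $C(K)\to E_0$. Since $E_0$ is reflexive, this map is integration against a countably additive $E_0$-valued Borel measure $m_{f'}$, for which the bounded convergence theorem holds (\cite{DS}, VI.7.3 and IV.10.10). Write $m=m_f$. We say that $m$ vanishes on a Borel set if it is zero on all Borel subsets of that set.

We have $m=n_l^{-1}\,m_{n_lf}$, so $m$ vanishes on the zero set of $n_l^{-1}\in C(K)$, for every $l$. A point of $K$ outside all these zero sets is the limit of a sequence in $\mathcal N$ along which every coordinate is eventually constant. Such a sequence converges in $\mathcal N$, so the point belongs to $\mathcal N$. Thus $m$ vanishes on $K\setminus\mathcal N$.

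\emph{Conclusion.} Let $h\in C(K)$ be supported in the open set $\{\lambda>2^{1/a}\}$. By (\ref{eq-mult}), extended by continuity, and the upper bound in (\ref{eq-growth}),
$$\Big\|\int h\,dm\Big\|\leq\|h\lambda^{-j}\|_\infty\,\Big\|\int\lambda^j\,dm\Big\|\longrightarrow0\qquad(j\to\infty).$$
So $m$ vanishes on $\{\lambda>2^{1/a}\}$. If $m$ vanished on $\{\lambda\geq2^{1/b}\}$, then $\int(2^{-1/b}\lambda)^j\,dm$ would tend to $0$ by bounded convergence, against the lower bound in (\ref{eq-growth}). Hence $m$ does not vanish on $\mathcal N\cap\{2^{1/b}\leq\lambda\leq2^{1/a}\}$. In particular this set is non-empty, as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-class}]
It is clear that (ii) implies (i). Assume (i). By Theorem \ref{thm-conn}, $F\cap(1,2]$ is an interval containing $2$. So $G$ has property $(T)$ and is finitely generated, and $F$ is coanalytic by Lemma \ref{lem-coan}. This is (iii).

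Assume (iii), and put $\mathcal S=(1,\infty)\setminus F$. If $\mathcal S$ is empty, take $A=0$. Otherwise $\mathcal S$ satisfies the assumptions of Proposition \ref{prp-module}, which gives a module $A$ whose exponents in $(1,\infty)$ are exactly the elements of $\mathcal S$. The group $G$ of Proposition \ref{prp-encode} satisfies (ii).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-T2}]
Apply Propositions \ref{prp-module} and \ref{prp-encode} with $\mathcal S=[1,\infty)\setminus\{2\}$. Then $2\in\F_2(G)$. This is property $[T_2]$, because a cocycle of a countable group takes its values in a separable subrepresentation.
\end{proof}

Our classification is limited to degree two, and we do not claim that the groups above are finitely presented. Two questions remain.

\begin{q}
For $k\geq3$, does every set as in Theorem \ref{thm-class}(iii) occur as $\F_k(G)$ for a finitely generated group $G$?
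\end{q}

\begin{q}
Can $\F_2(G)$ be disconnected when $G$ is finitely presented, or hyperbolic?
\end{q}

\end{document}
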